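# Gromov–Uhlenbeck compactness for instantons without transversality or irreducibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu proved a compactness theorem for $SO(3)$ instantons on $\mathbb R\times M$, where $M$ has a cylindrical end $[0,\infty)\times\Sigma$. He assumed that the moduli space of flat connections on $\Sigma$ is smooth and that the flat connections on $M$ form an immersed Lagrangian with transverse double points. We remove both assumptions and allow any compact gauge group. The limit is a finite stable tree of instantons and holomorphic curves in a singular moduli space, with boundary on a singular Lagrangian. No energy is lost, and the components connect. We prove the same for the neck-stretching limit along any splitting of a closed oriented three-manifold, including Atiyah's original case of $SU(2)$ and a Heegaard splitting.

## 1. Introduction

### 1.1 Known results

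Atiyah [At] predicted that instantons on $\mathbb R\times Y$ degenerate to holomorphic strips when $Y$ is stretched along a surface. The best compactness results I know are the following.

- Dostoglou and Salamon [DS] treated mapping tori, with $SO(3)$ bundles nontrivial on the fibre.
- Duncan [Du] treated a neck-stretching limit for projective unitary bundles, with smooth moduli spaces and embedded Lagrangians.
- Xu [X, Theorems 1.4, 1.5] obtained the full bubble tree on $\mathbb R\times M$ and $\mathbb C\times\Sigma$. His $SO(3)$ bundle is nontrivial on each component of $\Sigma$, and his Lagrangian is immersed with transverse double points. He left neck stretching to future work.
- Daemi, Fukaya and Lipyanskiy [DFL] proved compactness for the mixed equation, and Wuebben [Wu] treated a collapsing compression body for that equation. Both use smooth $SO(3)$ moduli spaces.

Reducible connections occur in adiabatic limits on closed fibred four-manifolds [Ch, Ni, DJZ] and in Wehrheim's energy quantization on $\mathbb C\times\Sigma$ [W1]. Those problems have no Lagrangian boundary.

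### 1.2 Setting

Let $G\subset U(n)$ be a compact Lie group, with $\langle\xi,\eta\rangle=-\operatorname{tr}\xi\eta$, and let $Z\subset G$ be a finite central subgroup. A *bundle* is a principal $G/Z$-bundle $P$, and a *gauge transformation* is a section of $P\times_{G/Z}G$. The case $Z=1$ is ordinary gauge theory, and $(SU(2),\{\pm1\})$ is Xu's convention.

Let $\Sigma$ be a closed oriented Riemannian surface, possibly disconnected, with any bundle $Q$. Let $M,M^0,M^1$ be compact oriented Riemannian three-manifolds with boundary $\Sigma$, product collars, and bundles extending $Q$. We consider three geometries.

| Base $S$ | Four-manifold $X$ |
|---|---|
| $\mathbb C$ | $\mathbb C\times\Sigma$ |
| $\mathbb H=\mathbb R\times[0,\infty)$ | $\mathbb R\times(M\cup[0,\infty)\times\Sigma)$ |
| $S_T=\mathbb R\times[0,T]$, $T\ge1$ | $\mathbb R\times Y_T$, where $Y_T=M^0\cup[0,T]\times\Sigma\cup\overline{M^1}$ |

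Put $T=\infty$ in the first two cases. Write $z=s+it$ and $D(z,r)=\{y\in S:|y-z|\le r\}$. The projection $\pi:X\to S$ has fibre $\Sigma$ over interior points and $M$ over boundary points. On a strip, $M$ means $M^0$ or $M^1$ according to the boundary line.

An *instanton* is a smooth anti-self-dual connection $A$ on $X$ with $E(A)=\frac12\int|F_A|^2<\infty$. It determines
$$\mu=\pi_*(\tfrac12|F_A|^2d\mathrm{vol}),\qquad \mathsf b(z)=[A|_{\{z\}\times\Sigma}],\qquad \mathsf a(z)=[A|_{\pi^{-1}(z)}]\quad(z\in\partial S).$$
On gauge equivalence classes we use the metric $d([B],[B'])=\inf_g\|B\cdot g-B'\|_{L^2}$.

Let $\mathcal R$ and $\mathcal L$ be the moduli spaces of flat connections on $\Sigma$ and $M$, and let $\iota:\mathcal L\to\mathcal R$ be restriction. Both spaces are compact in the $C^\infty$ topology, which therefore agrees with the $d$-topology on them.

Let $\bar{\mathcal L}$ be obtained from $\mathcal L$ by collapsing each connected component of each fibre of $\iota$ to a point. It is compact and metrizable, by the monotone–light factorization theorem [Wh]. Fix a metric on it. If $\iota$ has finite fibres, as in [X], then $\bar{\mathcal L}=\mathcal L$. Let $\bar{\mathsf a}(z)\in\bar{\mathcal L}$ be the class of a point of $\mathcal L$ nearest to $\mathsf a(z)$. The choice of nearest point will not affect any limit.

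**Curves.** The space $\mathcal A(\Sigma)$ of $W^{2,2}$ connections has the complex structure $*$. A continuous map $u$ into $\mathcal R$ is *holomorphic* if $f\circ u$ is holomorphic for every gauge-invariant holomorphic function $f$ on an invariant open subset of $\mathcal A(\Sigma)$. This implies holomorphicity in the usual senses (Remark 4.3). Its energy density is the metric one of [KS]:
$$e_u(z)=\lim_{r\to0}\frac1{2\pi r^2}\int_0^{2\pi}d\big(u(z+re^{i\sigma}),u(z)\big)^2\,d\sigma .$$
For smooth maps into the smooth part of $\mathcal R$, this is $\frac12|du|^2$.

A *curve* on $S$ is a triple $(u,\gamma,W)$ such that:

- $W\subset S$ is finite;
- $u:S\to\mathcal R$ is continuous, and holomorphic in the interior;
- $e_u$ exists almost everywhere and $E(u)=\int e_u<\infty$;
- $\gamma:\partial S\setminus W\to\bar{\mathcal L}$ is a continuous lift of $u$.

The *end value* of a curve, at a point of $W$ or at an end of $S$, consists of the limit of $u$ and the limits of $\gamma$ along the adjacent boundary arcs, if any. End values of an instanton at the ends of $S$ are defined in the same way from $\mathsf b$ and $\bar{\mathsf a}$.

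**Frames.** Let $A_i$ be instantons over bases $S^i$, which are all $\mathbb C$, all $\mathbb H$, or strips $S_{T_i}$ with $T_i\to\infty$. A *frame* $v$ is a sequence of maps $\varphi_i(z)=z_i\pm\rho_iz$, with $z_i\in S^i$ and with either $\rho_i\equiv1$ or $\rho_i\to\infty$. It must be of one of three types, each with a model base $S_v$.

- *Interior:* $\operatorname{dist}(z_i,\partial S^i)/\rho_i\to\infty$, and $S_v=\mathbb C$.
- *Boundary:* the $z_i$ all lie on the bottom line or all on the top line, $T_i/\rho_i\to\infty$, and $S_v=\mathbb H$.
- *Strip:* $z_i\in\mathbb R$, $\rho_i=T_i$, and $S_v=\mathbb R\times[0,1]$.

The minus sign is used only for boundary frames on the top line. Put $\nu_i=(\varphi_i^{-1})_*\mu_i$.

If $\rho_i\equiv1$, we call $v$ an *instanton frame*. Convergence in $v$ means Uhlenbeck convergence of the translated connections to an instanton $A_v$ with a finitely supported bubbling measure $\mathbf m_v$. Put $E_v=E(A_v)+|\mathbf m_v|$.

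If $\rho_i\to\infty$, we call $v$ a *curve frame*. Convergence in $v$ to a curve $(u,\gamma,W)$ with masses $m_w>0$ means the following.

**(C1)** If $y_i\to y\in S_v\setminus W$, then $\mathsf b_i(\varphi_i(y_i))\to u(y)$ in $C^\infty$ modulo gauge. If also $y_i\in\partial S_v$, then $\mathsf a_i(\varphi_i(y_i))$ is precompact in $C^\infty$ modulo gauge, and all its limit points lie in the class $\gamma(y)\subset\mathcal L$.

**(C2)** $\nu_i\to e_u\,ds\,dt+\sum_{w\in W}m_w\delta_w$ against compactly supported continuous functions on $S_v$, boundary included.

In this case put $E_v=E(u)$.

### 1.3 Results

**Theorem 1.** *Let $G,Z,\Sigma,M$ and the bundles be arbitrary. Let $A_i$ be non-flat instantons of bounded energy over $S=\mathbb H$ or $S=\mathbb C$. After passing to a subsequence, there is a finite rooted tree of frames, whose root has base $S$, such that $A_i$ converges in every frame, all end values exist, and the following hold.*

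1. *(Shape.) Instanton frames are leaves. The children of a curve frame $v$ correspond bijectively to the points $w\in W_v$. The child $v'$ at $w$ satisfies $\varphi_{v,i}^{-1}\varphi_{v',i}\to w$. It is a boundary frame if $w\in\partial S_v$, and an interior frame otherwise.*
2. *(Energy.) The mass $m_w$ is the sum of the energies in the subtree at $w$, and $\lim E(A_i)=\sum_vE_v$.*
3. *(Matching.) The end value of $v$ at $w$ equals that of $v'$ at infinity. The end values of $A_i$ converge to that of the root.*
4. *(Stability.) Instanton frames have $E_v>0$. If $u_v$ is constant, then either $|W_v|\ge2$, or $S_v=\mathbb H$ and $W_v$ contains an interior point.*

**Theorem 2.** *Let $A_i$ be non-flat instantons of bounded energy on $\mathbb R\times Y_{T_i}$, with $T_i\to\infty$ and with arbitrary $G,Z,\Sigma,M^0,M^1$ and bundles. After passing to a subsequence, there are strip frames $v_1,\dots,v_k$, whose centres satisfy $(z_{j+1,i}-z_{j,i})/T_i\to+\infty$, with the following properties.*

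- *Each $v_j$ is the root of a finite tree of frames in which $A_i$ converges. Shape, masses, matching at nodes, and stability of non-root vertices are as in Theorem 1.*
- *Each root has $u$ nonconstant or $W\neq\emptyset$.*
- *The end value of $v_j$ at $+\infty$ equals that of $v_{j+1}$ at $-\infty$. The end values of $A_i$ converge to the two outer end values of the chain.*
- *$\lim E(A_i)=\sum_vE_v$, summed over all the trees.*

Under Xu's hypotheses, the limit in Theorem 1 is a stable scaled instanton in his sense. New cases include $SU(n)$ on handlebodies and knot complements. Theorem 1 is also new for Xu's own class of bundles. For example, if $M$ is the connected sum of $[0,1]\times\Sigma'$ with the Poincaré sphere, then $\iota$ has three-dimensional fibres.

These are compactness theorems for the unperturbed equation. I make no claim about gluing or Floer homology, about motion inside a connected fibre of $\iota$, or about pointwise convergence of energy densities.

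**Method.** From Xu I take the idea of viewing a half-annulus as a path of connections on the double of $M$. I replace his quadratic isoperimetric inequality by the Łojasiewicz–Simon inequality, used on cylinders in [Si, MMR]. This gives (C1).

The weaker inequality does not exclude a diffuse loss of energy along the boundary or in the singular locus. A similar difficulty arises for degenerate gradient flows [AR]. The main new step, in Sections 4 and 5, excludes this loss. We express the energy through two gauge-invariant scalar potentials, estimate them by curve selection, and apply a covering argument in the target.

## 2. Standard tools

Over $S\times\Sigma$ write $A=B+\phi\,ds+\psi\,dt$, and put $v_s=\partial_sB-d_B\phi$ and $v_t=\partial_tB-d_B\psi$. The anti-self-duality equation is
$$v_t=*v_s,\qquad \partial_s\psi-\partial_t\phi+[\phi,\psi]=-*F_B. \tag{2.1}$$
Over $\mathbb R\times M$, in temporal gauge, it is $\partial_sA=-*F_A$. Thus $\mu$ has interior density
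$$\mathcal E=\|v_s\|_{L^2(\Sigma)}^2+\|F_B\|_{L^2(\Sigma)}^2$$
and boundary density $\|F_{\mathsf a(s)}\|^2_{L^2(M)}$. By (2.1), $\mathsf b$ has $d$-speed at most $\sqrt{\mathcal E}$ along any unit-speed path.

We use the following forms of Uhlenbeck's theorems [DK, §§2.3, 4.4; W2]. Our gauge group has finite index in the automorphism group of the bundle, so $Z$ does not affect them.

**(U1)** A bounded-energy sequence of anti-self-dual connections on exhausting subsets of $X$ has a subsequence converging to an instanton, smoothly modulo gauge away from a finite set. The energy measures converge to that of the limit plus a positive measure on that set.

**(U2)** If $\mu(D(z,1))$ is small, then $\mathcal E(z)\le C\mu(D(z,1))$. If $\mu_i(D(z_i,1))\to0$, then a subsequence of $\mathsf b_i(z_i)$ converges smoothly modulo gauge to a point of $\mathcal R$. The same holds for $\mathsf a_i(z_i)$ and $\mathcal L$ at boundary points.

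**(U3)** On a closed three-manifold, a sequence of $W^{1,2}$ connections with $\|F\|_{L^2}\to0$ has a subsequence gauge equivalent to $\Gamma+a_i$, where $\Gamma$ is flat, $d_\Gamma^*a_i=0$, and $a_i\to0$ in $W^{1,2}$.

In (U3), weak compactness and the local slice theorem give $a_i\to0$ in $L^4$. The elliptic estimate for $d_\Gamma+d_\Gamma^*$ then gives convergence in $W^{1,2}$. By (U2), the relevant spaces $\mathcal R$ and $\mathcal L$ are nonempty whenever an instanton exists.

We also use two finite-dimensional results of Łojasiewicz [Ło].

- *Gradient inequality.* An analytic germ $f$ with $f(0)=0$ satisfies $|f|^{1-\theta}\le C|\nabla f|$ near $0$, for some $\theta\in(0,\frac12]$.
- *Curve selection.* If $p$ is in the closure of a semianalytic set, there is an analytic arc starting at $p$ and lying in the set for small positive times.

Fix a reference connection on the three-manifold that is pulled back from $\Sigma$ on the collars and the cylindrical part. Pull it back to $X$ and to the closed manifolds
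$$N=S^1\times\Sigma,\qquad N=M\cup[0,\pi]\times\Sigma\cup\overline M,\qquad N=Y_1 .$$
Let $CS$ be the real-valued Chern–Simons functional on $N$ that vanishes at the reference connection, with $dCS_A(a)=\int_N\langle F_A\wedge a\rangle$. The trace form defines a fixed real multiple of a rational characteristic class. Hence gauge transformations change $CS$ by elements of a fixed group $\kappa\mathbb Z$, with $\kappa>0$.

The next lemma is a global form of a known inequality [MMR, Chapter 4].

**Lemma 2.1.** *There is a finite union $\Lambda=-\Lambda\ni0$ of cosets of $\kappa\mathbb Z$, and there are $\theta\in(0,\frac12]$ and $C$, with the following property. Put $\delta=\operatorname{dist}(\cdot,\Lambda)$. Every $W^{1,2}$ connection $A$ on one of the manifolds $N$ satisfies*
$$\delta(CS(A))^{1-\theta}\le C\|F_A\|_{L^2(N)}.$$

*Proof.* Let $\Gamma$ be flat, and put $f(a)=CS(\Gamma+a)-CS(\Gamma)$ on $\ker d_\Gamma^*\subset W^{1,2}$. Its $L^2$-gradient $\nabla f(a)$ is the projection of $*F_{\Gamma+a}$ to $\ker d_\Gamma^*\subset L^2$. This is a polynomial map. Its derivative at $0$ has as kernel the space $V$ of harmonic forms, and is an isomorphism between the orthogonal complements of $V$.

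The implicit function theorem gives an analytic germ $y:V\to V^\perp$ with $\nabla f(x+y(x))\in V$. Put $f_0(x)=f(x+y(x))$, so that $\nabla f_0(x)=\nabla f(x+y(x))$. For small $a=x+y(x)+y'$ with $y'\in V^\perp$, we have
$$\|y'\|_{W^{1,2}}+|\nabla f_0(x)|\le C\|\nabla f(a)\|_{L^2},\qquad |f(a)-f_0(x)|\le C\|y'\|_{W^{1,2}}^2.$$
The gradient inequality for $f_0$ therefore gives
$$|f(a)|^{1-\theta_\Gamma}\le C_\Gamma\|F_{\Gamma+a}\|_{L^2}\qquad\text{for small }a. \tag{2.2}$$

By (2.2) and (U3), $CS$ has finitely many critical values modulo $\kappa$. Choose $\Lambda$ to contain them all. If the lemma failed for $\theta=1/i$ and $C=i$ for every $i\geq2$, the counterexamples would have $\|F\|_{L^2}\to0$, because $\delta$ is bounded. Then (U3) and (2.2) give a contradiction. ∎

Let $\hbar>0$ be the least distance between distinct points of $\Lambda$.

## 3. Necks and oscillation

A *neck* is a region $\Omega\subset S$ of one of the following kinds, with $\tau$ ranging over an interval.

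1. An annulus $z=z_0+e^{\tau+i\sigma}$, where $1\le\rho:=e^\tau<\operatorname{dist}(z_0,\partial S)$.
2. A half-annulus $z=z_0\pm e^{\tau+i\sigma}$ centred on $\partial S$, where $1\le\rho:=e^\tau<T$.
3. A piece of strip $z=T(\tau+i\sigma)$, $0\le\sigma\le1$, where $\rho:=T$.

The preimage in $X$ of a cross-section $\{\tau=\text{const}\}$ is the corresponding manifold $N$, with its $\sigma$-direction stretched by $\rho$. Choose a gauge on $X$ whose $dt$-component vanishes on $\partial S\times\Sigma$. The induced connections $A_\tau$ on $N$ are then continuous and piecewise smooth, hence $W^{1,2}$.

Put $c(\tau)=CS(A_\tau)$. Orient $N$ so that, by Stokes' theorem, $q=c'$ is the energy per unit $\tau$. The Chern–Weil form of the reference connection vanishes on $X$. So in cases 1 and 2,
$$c(\tau)=\mu(D(z_0,e^\tau)). \tag{3.1}$$

The restriction of an anti-self-dual form to any hyperplane has half its squared norm. Therefore
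$$q=\rho\,\|F_{A_\tau}\|^2_{L^2(M\text{-pieces})}+\int\Big(\|F_{A_\tau}(\partial_\sigma,\cdot)\|^2_{L^2(\Sigma)}+\rho^2\|F_B\|^2_{L^2(\Sigma)}\Big)d\sigma .$$
Since $\rho\ge1$, we have $q\ge\|F_{A_\tau}\|_{L^2(N)}^2$. Hence
$$\delta(c)^{1-\theta}\le C\sqrt q,\qquad \int\rho^2\mathcal E\,d\sigma\le q. \tag{3.2}$$

**Lemma 3.1.** *Let $\Omega$ be a neck over the interval $I$.*

*(a) If $|I|=1$, then $\delta(c(\tau))\le C\mu(\Omega)^{1/2}$ for all $\tau\in I$.*

*(b) If $\mu(\Omega)\le1$, then $\int_\Omega\rho^{-1}\sqrt{\mathcal E}\,ds\,dt\le C\mu(\Omega)^\theta$, with $C$ independent of $I$.*

*Proof.* (a) At some point of $I$ we have $q\le\mu(\Omega)$. Apply (3.2) there. The function $c$ varies by at most $\mu(\Omega)$ on $I$, and $\delta$ is bounded and 1-Lipschitz. This gives the claim.

(b) By Cauchy–Schwarz and (3.2), the integral is at most $C\int_I\sqrt q\,d\tau$. On the open set $\{q>0\}$, the function $c$ takes values in $\Lambda$ only countably often. Elsewhere on that set, $\sqrt q\le C\delta(c)^{\theta-1}c'$. Thus
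$$\int_I\sqrt q\,d\tau\le C\int_{c(I)}\delta(y)^{\theta-1}dy\le C\mu(\Omega)^\theta,$$
because $c(I)$ has length $\mu(\Omega)$ and $\Lambda$ is $\hbar$-separated. ∎

**Lemma 3.2.** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $J\subset\partial S$ be an interval with $\operatorname{diam}\mathsf b(J)\le\eta$ and $\mu(D(z,1))\le\eta$ for all $z\in J$. Then $\operatorname{diam}\bar{\mathsf a}(J)\le\varepsilon$.*

*Proof.* Take counterexamples with $\eta_i\to0$. By (U2), $\sup_{J_i}d(\mathsf a_i,\mathcal L)\to0$. After passing to a subsequence, the connected sets $\mathsf a_i(J_i)$ converge in Hausdorff distance to a compact connected set $\mathcal C\subset\mathcal L$.

By (U2), each point of $\mathcal C$ is a smooth subsequential limit of points $\mathsf a_i(z_i)$ with $z_i\in J_i$. Since $\operatorname{diam}\mathsf b_i(J_i)\to0$, the set $\iota(\mathcal C)$ is a point. So $\mathcal C$ maps to one point of $\bar{\mathcal L}$. Uniform continuity of $\mathcal L\to\bar{\mathcal L}$ gives $\operatorname{diam}\bar{\mathsf a}_i(J_i)\to0$, a contradiction. ∎

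For a disc or neck $\Omega$, put
$$\operatorname{osc}\Omega=\operatorname{diam}\mathsf b(\Omega)+\sum_J\operatorname{diam}\bar{\mathsf a}(J),$$
where $J$ runs over the components of $\Omega\cap\partial S$.

**Proposition 3.3.** *There is a nondecreasing function $\varpi:[0,\infty)\to[0,\infty]$, independent of $A$ and $T$, with $\varpi(E)\to0$ as $E\to0$, such that the following hold.*

*(a) $\operatorname{osc}D(w,r)\le\varpi(\mu(D(w,10r)))$ for $1\le r\le T/100$.*

*(b) Let $\Omega$ be a neck on which $\rho\ge100$, and obtain $\Omega'$ by shortening its $\tau$-interval by $1$ at each finite end. Then $\operatorname{osc}\Omega'\le\varpi(\mu(\Omega))$.*

*Proof.* Let $E$ be the energy on the right side, and assume it is small. By Lemma 3.2, it suffices to bound the diameter of the image of $\mathsf b$ by $CE^\theta$.

(a) Put $D=D(w,r)$ and fix $z\in D$. The set $D$ is convex and has area at least $\pi r^2/2$. Integrating the speed of $\mathsf b$ along segments from $z$ gives
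$$\frac1{|D|}\int_Dd(\mathsf b(z),\mathsf b(y))\,dy\le C\int_{D(z,2r)}\frac{\sqrt{\mathcal E(y)}}{|y-z|}\,dy .$$
Let $t_0=\operatorname{dist}(z,\partial S)$, and split the last integral into three parts.

- The part $|y-z|\le1$ is at most $C\sqrt E$, by (U2).
- The part $1\le|y-z|<t_0$ is at most $CE^\theta$, by Lemma 3.1(b) for an annulus.
- The remaining part is empty unless $t_0\le2r$. In that case let $z'$ be the boundary point nearest to $z$. On this part, $\max(1,|y-z'|)\le2|y-z|\le4r$. Apply Cauchy–Schwarz on $D(z',1)$, and Lemma 3.1(b) on the half-annulus $1\le|y-z'|\le4r$. Both regions lie in $D(w,10r)$, so this part is at most $CE^\theta$.

The bound holds for every $z\in D$. The triangle inequality now bounds the diameter.

(b) Each cross-section of $\Omega'$ is covered by a bounded number of discs $D(w,\rho/100)$ with $D(w,\rho/10)\subset\Omega$. By (a), its image has diameter at most $CE^\theta$. Next, $\rho^{-1}ds\,dt=\rho\,d\tau\,d\sigma$. So Lemma 3.1(b) and Fubini's theorem give a line $\{\sigma=\text{const}\}$ whose image has length at most $CE^\theta$. This line meets every cross-section. ∎

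**Corollary 3.4.** *Every instanton has end values. Over $\mathbb C$ or $\mathbb H$, its energy lies in $\Lambda$.*

*Proof.* Apply Proposition 3.3(b) and (U2) on the infinite necks at the ends. For the energy, let $\tau\to\infty$ in (3.1) and Lemma 3.1(a). ∎

## 4. Two potentials

Fix $x=[B_0]\in\mathcal R$. Write $d_0=d_{B_0}$. Let $K$ be the stabilizer of $B_0$, with Lie algebra $\mathfrak k$, and let $\mathcal H$ be the space of harmonic adjoint-valued 1-forms. Denote by $\mathcal R(x,\epsilon)$ the open $\epsilon$-ball in $\mathcal R$. Constants in this section may depend on $x$. Write $(\cdot,\cdot)$ for the $L^2$ product, and put $\omega(a,b)=\int_\Sigma\langle a\wedge b\rangle$.

We recall the slice theorem and the Kuranishi construction [DK, §4.2]. A neighbourhood of the orbit of $B_0$ is analytically isomorphic to the bundle over that orbit associated with a $K$-invariant ball in $\ker d_0^*$. The flat connections in this slice lie in the image of an analytic $K$-equivariant map into the slice,
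$$\beta(\alpha)=B_0+\alpha+O(|\alpha|^2),\qquad \alpha\in\mathcal H\text{ small},$$
where $\alpha$ is the harmonic part of $\beta(\alpha)-B_0$.

The same statements hold in the space $\mathcal A(M)$ of $W^{3,2}$ connections, with the boundary condition $*a|_\Sigma=0$ in the slice. They follow from Hodge theory and the analytic implicit function theorem, and require no transversality.

**Lemma 4.1.** *As $\alpha,\alpha'\to0$,*
$$d([\beta(\alpha)],[\beta(\alpha')])=(1+o(1))\min_{k\in K}|\alpha\cdot k-\alpha'| .$$
*Consequently, for small $\epsilon$, the number of $\epsilon$-separated points in any closed $2\epsilon$-ball of $\mathcal R$ is bounded independently of the ball and of $\epsilon$.*

*Proof.* Regard gauge transformations as sections of the algebra bundle associated with the real span of $G$ in the matrix algebra. Let $a,a'$ be coclosed, with sup norms at most $\eta$. Then
$$\|(B_0+a)\cdot g-(B_0+a')\|=\|d_0g+ag-ga'\|.$$

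There is $k\in K$ with $\|g-k\|\le C\|d_0g\|$. Indeed, the Poincaré inequality gives a parallel section $g_0$ within $C\|d_0g\|$ of $g$. Its pointwise distance to $G$ is locally constant, hence at most $C\|d_0g\|$. If $\|d_0g\|$ is small, let $k$ be the nearest-point projection of $g_0$ to $G$, which is parallel. Otherwise take $k=1$.

The form $ak-ka'$ is coclosed, hence orthogonal to $d_0g$. The remainder $a(g-k)-(g-k)a'$ has norm at most $C\eta\|d_0g\|$. Therefore
$$\|d_0g+ag-ga'\|\ge(1-C\eta)\|ak-ka'\|.$$
The opposite bound on $d$ follows by taking $g\in K$. Since $\beta$ is equivariant and its derivative at $0$ is the inclusion, the first claim follows.

Thus the compact space $\mathcal R$ is locally bi-Lipschitz to subsets of spaces $\mathcal H/K$. Separated points in a ball of $\mathcal H/K$ lift to equally separated points in a Euclidean ball of the same radius. This proves the second claim. ∎

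The next construction is a local form of the Donaldson and Wess–Zumino functionals; compare [Do, RSW].

**Lemma 4.2.** *There is a gauge-invariant real-analytic function $\Psi$ near the orbit of $B_0$ such that the 1-form $\lambda(b)=-d\Psi(*b)$ satisfies*
$$d\lambda=\omega,\qquad \lambda_B(d_B\xi)=\int_\Sigma\langle F_B,\xi\rangle,\qquad\lambda_{B_0}=0. \tag{4.1}$$
*For small $\epsilon$, $\Psi$ is $C\epsilon$-Lipschitz on $\mathcal R(x,\epsilon)$. Moreover*
$$\Psi(y)=(\tfrac14+o(1))\,d(x,y)^2\qquad\text{as }y\to x\text{ in }\mathcal R. \tag{4.2}$$

*Proof.* Write $B=B_0+a$ and $\Psi_0=\frac14\|a\|^2$. The complex gauge group acts holomorphically on the right, by $\bar\partial_B\mapsto g^{-1}\bar\partial_Bg$. Let $X_\xi$ be its generating vector fields, so that $X_\xi=d_B\xi$ for real $\xi$. For real $\xi$ put
$$\ell_\xi(B)=-\tfrac12(a,d_0\xi)+\tfrac i2\,\omega(a,d_0\xi).$$
This function is complex linear in $a$, and $\operatorname{Re}\ell_\xi=-X_\xi\Psi_0$. Hence the holomorphic function
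$$X_\xi\ell_\eta-X_\eta\ell_\xi-\ell_{[\xi,\eta]}$$
has zero real part, and is constant. Its value at $B_0$ is $i\omega(d_0\xi,d_0\eta)=0$. Extend $\ell$ complex linearly in $\xi$.

For fixed $B$, consider the holomorphic 1-form on the complex gauge group whose value at $g$ on the left-invariant field $\xi$ is $\ell_\xi(Bg)$. We have just shown that it is closed. Let $\mathcal I(B,g)$ be its primitive near $g=1$, with $\mathcal I(B,1)=0$. Differentiating in $g'$ shows that
$$\mathcal I(B,gg')=\mathcal I(B,g)+\mathcal I(Bg,g').$$
Also $\mathcal I(B,k)=0$ for $k\in K^{\mathbb C}$ near $1$, because $\ell_\xi=0$ for $\xi\in\mathfrak k$.

By Hodge theory, the map
$$\mathcal H\times(\mathfrak k^\perp)^{\mathbb C}\to\mathcal A(\Sigma),\qquad(\alpha,\xi)\mapsto(B_0+\alpha)e^\xi \tag{4.3}$$
is a local biholomorphism. Define a holomorphic function by $\Theta((B_0+\alpha)e^\xi)=\mathcal I(B_0+\alpha,e^\xi)$. It is $K$-invariant, since the construction is $K$-equivariant.

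Let $B=(B_0+\alpha)e^\xi$, and let $g$ be near $1$. Write $e^\xi g=ke^{\xi'}$, with $k\in K^{\mathbb C}$ near $1$ and $\xi'\in(\mathfrak k^\perp)^{\mathbb C}$ small. Since $K^{\mathbb C}$ preserves $B_0+\mathcal H$,
$$\Theta(Bg)=\mathcal I((B_0+\alpha)k,e^{\xi'})=\mathcal I(B_0+\alpha,e^\xi g)=\Theta(B)+\mathcal I(B,g).$$
Thus $X_\xi\Theta=\ell_\xi$ for all $\xi$. Also $\Theta$ vanishes on $B_0+\mathcal H$. It follows that $d\Theta_{B_0}=0$.

Put $\Psi=\Psi_0+\operatorname{Re}\Theta$. It is $K$-invariant and is annihilated by the real fields $X_\xi$. By the slice theorem it extends to an invariant function near the orbit. Near $B_0$ we have $\lambda=\frac12\omega(a,\cdot)+d\operatorname{Im}\Theta$. Hence $d\lambda=\omega$, $\lambda_{B_0}=0$, and
$$\lambda(d_B\xi)=\tfrac12\omega(a,d_B\xi+d_0\xi)=\tfrac12\int_\Sigma\langle d_Ba+d_0a,\xi\rangle=\int_\Sigma\langle F_B,\xi\rangle .$$

Finally, $\Theta(\beta(\alpha))=O(|\alpha|^3)$. So $\Psi\circ\beta$ is a $K$-invariant analytic function of the form $\frac14|\alpha|^2+O(|\alpha|^3)$. Lemma 4.1 gives the last two assertions. ∎

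**Remark 4.3.** In the chart (4.3), small gauge transformations change $\alpha$ by elements of $K^{\mathbb C}$. So every $K$-invariant holomorphic function of $\alpha$ is a test function in our definition of holomorphicity. These are the holomorphic functions on the usual local model $\mathcal H/\!/K^{\mathbb C}$. In Xu's setting they are all the local holomorphic functions on $\mathcal R$. For $SU(n)$, they include the pullbacks of local holomorphic functions on the projective moduli space of semistable bundles, under the classifying map of the family $\bar\partial_{B_0+\alpha}$.

The next lemma replaces the assumption that $\mathcal L$ is an immersed Lagrangian.

**Lemma 4.4.** *On an invariant neighbourhood of $\iota^{-1}(x)$ in $\mathcal A(M)$ there is a gauge-invariant analytic function $h$ with*
$$dh_A(a)=\int_M\langle F_A\wedge a\rangle-\lambda_{A|_\Sigma}(a|_\Sigma). \tag{4.4}$$
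*For small $\epsilon$ and all $l,l'\in\iota^{-1}(\mathcal R(x,\epsilon))$,*
$$|h(l)-h(l')|\le C\epsilon\,d(\iota l,\iota l'). \tag{4.5}$$

*Proof.* If the fibre is empty there is nothing to prove.

*Local primitives.* By Stokes' theorem, the first 1-form on the right of (4.4) has exterior derivative $\omega(a|_\Sigma,b|_\Sigma)$. Its value on $d_A\xi$ is $\int_\Sigma\langle F_A,\xi\rangle$. By (4.1), the right side of (4.4) is therefore closed, invariant, and zero on gauge directions. So near each $p\in\iota^{-1}(x)$ it has a gauge-invariant analytic primitive $h_p$ with $h_p(p)=0$.

*Comparison of two primitives.* Let $Y_p$ be the set of flat connections in a small slice at $p$. It is an analytic subset of a finite-dimensional Kuranishi manifold, namely the zero set of $\|F\|^2_{L^2}$. Put boundary values into the slice at $B_0$ and take harmonic parts. This gives an analytic map $\alpha_p$ to $\mathcal H$, with $\alpha_p(p)=0$, such that $l|_\Sigma$ is gauge equivalent to $\beta(\alpha_p(l))$ for $l\in Y_p$. The gauge transformation depends analytically on $l$.

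The form $\lambda'=\beta^*\lambda$ vanishes at $0$. Let $C_0$ be a Lipschitz constant for it near $0$.

Fix $p,p'\in\iota^{-1}(x)$, possibly far apart. For $l\in Y_p$, $l'\in Y_{p'}$ and $k\in K$, put $\alpha=\alpha_p(l)\cdot k$ and $\alpha'=\alpha_{p'}(l')$. We claim that for $l$ near $p$, $l'$ near $p'$, and all $k$,
$$|h_p(l)-h_{p'}(l')|^2\le36C_0^2\,|\alpha-\alpha'|^2\big(|\alpha|^2+|\alpha'|^2\big). \tag{4.6}$$

Suppose not. The set where (4.6) fails is semianalytic. Since $K$ is compact, it accumulates at some point $(p,p',k_0)$. Curve selection gives an analytic arc $(l(t),l'(t),k(t))$ starting there, along which (4.6) fails for small $t>0$.

The connections on this arc are flat, and $\lambda$ vanishes on gauge directions at flat connections. Hence
$$h_p(l(t))=-\int_0^t\lambda'_{\alpha}(\dot\alpha),\qquad h_{p'}(l'(t))=-\int_0^t\lambda'_{\alpha'}(\dot\alpha').$$
The two integrands differ by at most
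$$C_0\big(|\alpha-\alpha'|\,|\dot\alpha|+|\alpha'|\,|\dot\alpha-\dot\alpha'|\big).$$

An analytic arc $y$ in Euclidean space with $y(0)=0$ has length at most $2|y(t)|$ on $[0,t]$ for small $t$, as its leading Taylor term shows. In particular $\sup_{[0,t]}|y|\le2|y(t)|$. Apply this to $\alpha$, $\alpha'$ and $\alpha-\alpha'$. At time $t$ we obtain
$$|h_p(l)-h_{p'}(l')|\le4C_0|\alpha-\alpha'|\,(|\alpha|+|\alpha'|).$$
Since $4\sqrt2<6$, this implies (4.6), a contradiction.

*Patching.* Take $p'=l'=p$ in (4.6). With Lemma 4.1, this shows that $h_p$ vanishes on $\iota^{-1}(x)$ near $p$.

In the metrizable space of gauge equivalence classes, cover $\iota^{-1}(x)$ by finitely many open sets $V_j'$ with $\overline{V_j'}\subset V_j$, where $h_{p_j}$ is defined on the open set $V_j$ and vanishes on $V_j\cap\iota^{-1}(x)$. Differences of primitives are locally constant. So the sets
$$\{h_{p_j}\ne h_{p_k}\}\cap\overline{V'_j}\cap\overline{V'_k}$$
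are closed and miss the fibre. Remove them from $\bigcup V_j'$. On what remains, the primitives patch to a function $h$.

Finitely many of the neighbourhoods on which (4.6) holds cover $\iota^{-1}(x)\times\iota^{-1}(x)$. By compactness of $\mathcal L$, for small $\epsilon$ they cover all the pairs in (4.5). Minimize over $k$ in (4.6) and apply Lemma 4.1 to obtain (4.5). ∎

**Lemma 4.5.** *Let $A$ be an instanton and $\chi\in C_c^\infty(S)$. Suppose that $\Psi\circ\mathsf b$ is defined on $\operatorname{supp}\chi$, and $h\circ\mathsf a$ on $\operatorname{supp}\chi\cap\partial S$. Then*
$$\int\chi\,d\mu=-\int_S\nabla\chi\cdot\nabla(\Psi\circ\mathsf b)\,ds\,dt+\int_{\partial S}(h\circ\mathsf a)\,d\chi. \tag{4.7}$$

*Proof.* Write $\Psi$ and $h$ for the compositions. Gauge invariance and $v_t=*v_s$ give $\partial_s\Psi=\lambda(v_t)$ and $\partial_t\Psi=-\lambda(v_s)$.

Compute at one point of $S$, in a gauge with $\phi=\psi=0$ on that fibre. By (4.1) and (2.1),
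$$(\partial_s^2+\partial_t^2)\Psi=\omega(v_s,v_t)-\int_\Sigma\langle F_B,\partial_s\psi-\partial_t\phi\rangle=\mathcal E .$$
On the line $t=0$, equation (4.4) and $\partial_sA=-*F_A$ give
$$\|F_{\mathsf a}\|^2_{L^2(M)}=\partial_t\Psi-\partial_sh .$$
Multiply both identities by $\chi$ and integrate by parts. The boundary terms containing $\partial_t\Psi$ cancel. The top line of a strip is treated by rotating the base through $\pi$. ∎

## 5. Convergence in one frame

From now on $E(A_i)$ is bounded. In any frame $v$ we may pass to a subsequence so that $\nu_i$ converges to a finite measure $\nu=\nu_v$ on $S_v$.

**Lemma 5.1.** *If $S_v$ is $\mathbb C$ or $\mathbb H$, then $\nu(S_v)\in\Lambda$. In every curve frame, $\nu(\{w\})\in\Lambda$ for all $w\in S_v$.*

*Proof.* Pass to the limit in (3.1) and Lemma 3.1(a). For radii $r$ such that the circle $|z-w|=r$ is $\nu$-null, we get
$$\delta\big(\nu(D(w,r))\big)\le C\,\nu\big(\{r\le|z-w|\le3r\}\big)^{1/2},$$
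provided that the corresponding regions in $S^i$ are necks. For the first claim take $w=0$ and $r\to\infty$. For the second let $r\to0$. This is allowed because $\rho_ir\ge1$ for each fixed $r$ and large $i$. ∎

**Proposition 5.2.** *In every frame, a subsequence of $A_i$ converges, and the limit has end values.*

*Proof.* For instanton frames this is (U1) and Corollary 3.4. Consider a curve frame. Let $W$ be the set of atoms of $\nu$, with masses $m_w$. It is finite, since $m_w\ge\hbar$. Put $U=S_v\setminus W$.

**Step 1: the limit curve.** For $z\in U$, Proposition 3.3(a) gives
$$\lim_{r\to0}\limsup_{i\to\infty}\operatorname{osc}\varphi_i(D(z,r))=0. \tag{5.1}$$
Also $\mu_i(D(\varphi_i(y_i),1))\to0$ whenever $y_i\to z$, so (U2) applies at these points.

Choose a subsequence along which $\mathsf b_i\circ\varphi_i$ and $\bar{\mathsf a}_i\circ\varphi_i$ converge on countable dense subsets of $U$ and $U\cap\partial S_v$. By (5.1), they converge locally uniformly to continuous maps $u:U\to\mathcal R$ and $\gamma:U\cap\partial S_v\to\bar{\mathcal L}$. By (U2), this implies (C1), and $\gamma$ lifts $u$.

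If $f$ is gauge invariant and holomorphic, then
$$\partial_t(f\circ\mathsf b_i)=df(*v_s)=\sqrt{-1}\,\partial_s(f\circ\mathsf b_i).$$
By (C1), $f\circ u$ is a locally uniform limit of holomorphic functions. So $u$ is holomorphic.

The $\nu$-mass of a punctured neighbourhood of $w\in W$ tends to zero as the neighbourhood shrinks. The same holds at the ends of $S_v$. Apply Proposition 3.3(b) to the images under $\varphi_i$ of compact necks in these neighbourhoods, and let $i\to\infty$. The bound is independent of the length of the neck, so all end values exist. In particular $u$ extends continuously over $W$. It is holomorphic at interior points of $W$ by Riemann's removable singularity theorem.

**Step 2: a gradient bound.** The functions $\rho_i\sqrt{\mathcal E_i\circ\varphi_i}$ are bounded in $L^2$. Pass to a weak limit $\mathsf g\in L^2(S_v)$.

A real Lipschitz function $f$ on a subset of a metric space extends to the whole space with the same constant. In particular, a Lipschitz function on $\mathcal R$ extends to all classes of connections on $\Sigma$. The speed bound for $\mathsf b_i$ then passes to the limit, and gives
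$$f\circ u\in W^{1,2}_{\rm loc}(U),\qquad|\nabla(f\circ u)|\le\operatorname{Lip}(f)\,\mathsf g. \tag{5.2}$$
Here "local" includes neighbourhoods of boundary points.

**Step 3: a test inequality.** We claim that for each $x\in\mathcal R$ there is a positive integer $n(x)$ such that
$$\Big|\int\chi\,d\nu\Big|\le n(x)\,\epsilon\int|\nabla\chi|\,\mathsf g\,ds\,dt. \tag{5.3}$$
This is to hold for all $\epsilon\le1/n(x)$ and all $\chi\in C_c(U)\cap W^{1,2}$ whose support lies in $u^{-1}(\mathcal R(x,\epsilon))$ and meets at most one boundary line.

By reflection and mollification, we may assume that $\chi$ is smooth. Take the potentials $\Psi,h$ of $x$. By (4.5) and Lipschitz extension, there is a $C\epsilon$-Lipschitz function $H$ on $\mathcal R$ with $h=H\circ\iota$ on $\iota^{-1}(\mathcal R(x,\epsilon))$.

By (C1), the functions $\Psi\circ\mathsf b_i\circ\varphi_i$ are defined on $\operatorname{supp}\chi$ for large $i$, and converge uniformly to $\Psi\circ u$. Likewise $h\circ\mathsf a_i\circ\varphi_i\to H\circ u$ uniformly on the boundary part of the support.

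Identity (4.7) is invariant under rescaling. In its first term, move the derivative onto $\chi$, take the limit, and move the derivative back using (5.2). In its second term, take the limit and apply Stokes' theorem. We obtain
$$\int\chi\,d\nu=-\int\nabla\chi\cdot\nabla(\Psi\circ u)\,ds\,dt+\int d(H\circ u)\wedge d\chi. \tag{5.4}$$
The last term is absent if the support misses the boundary. Now Lemma 4.2 and (5.2) give (5.3).

**Step 4: $\nu$ is absolutely continuous on $U$.** The constants $n(x)$ need not be bounded, so put $\mathcal R_n=\{x:n(x)\le n\}$. These sets exhaust $\mathcal R$.

Let $\mathcal N\subset U$ be a compact set of area zero and small diameter. It may lie in the boundary. Choose $\zeta\in C_c^\infty(U)$, supported near $\mathcal N$, with $0\le\zeta\le1$ and $\zeta=1$ on $\mathcal N$.

Fix $n$, and let $\epsilon\le1/(3n)$ be small. Choose a maximal $\epsilon$-separated set $\{x_j\}\subset\mathcal R_n$, and put
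$$\chi_j=\zeta\cdot\max\{0,\,2-d(u,x_j)/\epsilon\}.$$
Then $\chi_j\ge0$, and $\sum_j\chi_j\ge1$ on $\mathcal N\cap u^{-1}(\overline{\mathcal R_n})$. By (5.2),
$$|\nabla\chi_j|\le\big(2|\nabla\zeta|+\zeta\mathsf g/\epsilon\big)\,\mathbf 1_{\{d(u,x_j)\le2\epsilon\}} .$$
By Lemma 4.1, these indicator functions have bounded sum, uniformly in $\epsilon$. Apply (5.3) at $x_j$ with radius $3\epsilon$, and sum over $j$:
$$\nu\big(\mathcal N\cap u^{-1}(\overline{\mathcal R_n})\big)\le Cn\int\big(\epsilon|\nabla\zeta|\,\mathsf g+\zeta\,\mathsf g^2\big)\,ds\,dt .$$
First let $\epsilon\to0$. Then shrink the support of $\zeta$ to $\mathcal N$. Since $\mathsf g\in L^2$, the left side is zero. Taking the union over $n$ gives $\nu(\mathcal N)=0$.

By inner regularity, $\nu|_U$ is absolutely continuous with respect to area. In particular it gives no mass to $\partial S_v\setminus W$.

**Step 5: the density.** Let $z\in U$ be an interior Lebesgue point of the density $\nu'$. Take the potential $\Psi$ of $x=u(z)$. By (5.4), the continuous function $\Psi\circ u$ has distributional Laplacian $\nu$ near $z$. It vanishes at $z$. Jensen's formula gives
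$$\frac1{2\pi}\int_0^{2\pi}\Psi\big(u(z+re^{i\sigma})\big)d\sigma=\frac1{2\pi}\int_0^r\frac{\nu(D(z,r'))}{r'}\,dr'=\frac{r^2}4\big(\nu'(z)+o(1)\big).$$
By (4.2), $e_u(z)$ exists and equals $\nu'(z)$. This proves (C2). ∎

## 6. Proofs of the theorems

We select scales by energy, as in the soft rescaling of [MS, §4.7] and [X, §7]. Subsequences are taken without further comment.

A *cluster of mass $m>0$* is an interior or boundary curve frame $y_i\pm R_iz$ whose limit measure is $m\delta_0$. By Lemma 5.1, $m\in\Lambda$.

Each atom $w$ of a curve frame $\varphi_i$ gives a cluster of mass $m_w$. Take $y_i=\varphi_i(w)$ and $R_i=\epsilon_i\rho_i$, with $\epsilon_i\to0$ sufficiently slowly. This is a boundary cluster exactly when $w$ is a boundary point.

**Lemma 6.1.** *For every cluster of mass $m$ there is a finite tree of convergent frames with total energy $m$, satisfying the shape, mass and stability conditions of Theorem 1. Its root has the same type as the cluster and has limit measure of total mass $m$. The centre and scale of the root satisfy $|z_i-y_i|+\rho_i=o(R_i)$.*

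*Proof.* We use induction on $\lfloor m/\hbar\rfloor$. Let $r_i\ge1$ be the least radius for which there is a point $z_i\in D(y_i,R_i)$ with
$$\mu_i(D(z_i,r_i))\ge m-\hbar/2 .$$
For large $i$, such radii exist and the minimum is attained. Since the limit measure of the cluster is $m\delta_0$, we have $r_i=o(R_i)$ and $|z_i-y_i|=o(R_i)$.

Define a frame $v$ as follows. Its scale is $\rho_i=1$ if $r_i$ is bounded, and $\rho_i=r_i$ if $r_i\to\infty$. If $\operatorname{dist}(z_i,\partial S^i)/\rho_i\to\infty$, its centre is $z_i$. If this ratio is bounded, its centre is the nearest boundary point. By Proposition 5.2, we may assume that $A_i$ converges in $v$.

By construction, $m-\hbar/2\le\nu_v(S_v)\le m$. Both $m$ and $\nu_v(S_v)$ lie in $\Lambda$. Hence
$$\nu_v(S_v)=m.$$

If $v$ is an instanton frame, then $E_v=m>0$, and $v$ is a leaf.

Suppose that $v$ is a curve frame. No atom $w$ has mass $m$, for otherwise the discs $D(\varphi_i(w),r_i/2)$ would contradict the minimality of $r_i$. By Lemma 5.1, every atom therefore has mass at most $m-\hbar$. Attach to each atom the tree given by the induction hypothesis. By (C2),
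$$m=E(u_v)+\sum_wm_w.$$
So the total energy is $m$. If $u_v$ is constant, there must be at least two atoms.

It remains to arrange the type of the root. An interior cluster always produces an interior frame. If a boundary cluster produces an interior frame $v$, insert a new root. Its centre is the boundary point nearest to $z_i$, and its scale is $\operatorname{dist}(z_i,\partial S^i)$. This scale is $o(R_i)$, and its ratio to $\rho_i$ tends to infinity. So the new frame has limit measure $m\delta_{\sqrt{-1}}$. By Proposition 5.2 it carries a curve of zero energy with one interior node, at which we attach $v$. This root is stable. ∎

**Lemma 6.2.** *Let $v'$ be the child attached in this way at an atom $w$ of a curve frame $v$. Then the end value of $v$ at $w$ equals that of $v'$ at infinity.*

*Proof.* Let $z_i',\rho_i'$ be the centre and scale of $v'$, and let $\rho_i$ be the scale of $v$. For large $R$, and then large $i$, the region
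$$\Omega_i(R)=\{z\in S^i:R\rho_i'\le|z-z_i'|\le\rho_i/R\}$$
is a neck. Its energy satisfies
$$\limsup_i\mu_i(\Omega_i(R))\le\nu_v(D(w,2/R))-\nu_{v'}(\{|z|<R\}).$$
As $R\to\infty$, the right side tends to $m_w-m_w=0$. By Proposition 3.3(b),
$$\lim_{R\to\infty}\limsup_{i\to\infty}\operatorname{osc}\Omega_i(R)=0.$$

Let $i\to\infty$ and then $R\to\infty$. On the outer edge, the values of $\mathsf b_i$ and $\bar{\mathsf a}_i$ tend to the end value of $v$ at $w$, by (C1). On the inner edge, they tend to the end value of $v'$ at infinity, by (C1) or (U1). So the two end values agree. ∎

**Proof of Theorem 1.** By Corollary 3.4, we may assume that $E(A_i)$ is a constant $m\ge\hbar$. If $R_i\to\infty$ sufficiently fast, the frame $z\mapsto R_iz$ is a cluster of mass $m$. Lemmas 6.1 and 6.2 give the tree and all the assertions except convergence of the end values of $A_i$.

The limit measure of the root has mass $m$. So the energy of the infinite neck $\{|z-z_i|\ge R\rho_i\}$ tends to zero as $i\to\infty$ and then $R\to\infty$. Proposition 3.3(b) gives the remaining assertion, as in Lemma 6.2. ∎

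**Proof of Theorem 2.** Regard all of $S_{T_i}$ as a neck, with nondecreasing Chern–Simons function $c_i:\mathbb R\to\mathbb R$. By Lemma 3.1(a), $c_i(\pm\infty)\in\Lambda$. The difference of these two values is $E(A_i)>0$. Subtracting elements of $\kappa\mathbb Z$ from the functions $c_i$ and taking a subsequence, we may assume that both values are independent of $i$.

For each of the finitely many gaps of $\Lambda$ between these values, choose a time at which $c_i$ equals the midpoint of the gap. We may assume that any two of these sequences of times either stay a bounded distance apart or diverge from each other. Choose one sequence from each bounded-distance class, and order them as $\tau_{1,i}<\dots<\tau_{k,i}$.

Let $v_j$ be the strip frame centred at $T_i\tau_{j,i}$. Apply Proposition 5.2 in each $v_j$. Attach trees at all atoms, using Lemmas 6.1 and 6.2.

Each measure $\nu_{v_j}$ is finite, so Lemma 3.1(a) gives
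$$\lim_{R\to\infty}\limsup_{i\to\infty}\delta\big(c_i(\tau_{j,i}\pm R)\big)=0. \tag{6.1}$$
On the other hand, $\delta(c_i(\tau_{j,i}))\ge\hbar/2$. Hence $\nu_{v_j}\ne0$. By (C2), the curve in $v_j$ is nonconstant or has a node.

For large $R$ and $i$, the function $c_i$ stays between two consecutive midpoints on the interval $[\tau_{j,i}+R,\ \tau_{j+1,i}-R]$. The energy of this neck is therefore at most
$$\delta\big(c_i(\tau_{j,i}+R)\big)+\delta\big(c_i(\tau_{j+1,i}-R)\big).$$
The two outer half-infinite necks satisfy the corresponding bound with one term. By (6.1), all these energies tend to zero as $i\to\infty$ and then $R\to\infty$. Thus
$$\lim E(A_i)=\sum_j\nu_{v_j}(S_{v_j})=\sum_vE_v .$$
Finally, apply Proposition 3.3(b) on the same necks, as in Lemma 6.2. Consecutive end values agree, and the end values of $A_i$ converge to the outer ones. ∎

## References

[AR] V. Agostiniani, R. Rossi, *Singular vanishing-viscosity limits of gradient flows: the finite-dimensional case*, arXiv:1611.08105.

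[At] M. Atiyah, *New invariants of 3- and 4-dimensional manifolds*, Proc. Sympos. Pure Math. 48 (1988).

[Ch] J. Chen, *Convergence of anti-self-dual connections on SU(n)-bundles over product of two Riemann surfaces*, Comm. Math. Phys. 196 (1998).

[DFL] A. Daemi, K. Fukaya, M. Lipyanskiy, *Lagrangians, SO(3)-instantons and mixed equation*, Geom. Funct. Anal. 34 (2024).

[DJZ] V. Datar, A. Jacob, Y. Zhang, *Adiabatic limits of anti-self-dual connections on collapsed K3 surfaces*, arXiv:1809.08583.

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[Do] S. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. 50 (1985).

[DS] S. Dostoglou, D. Salamon, *Self-dual instantons and holomorphic curves*, Ann. of Math. 139 (1994); corrigendum, 165 (2007).

[Du] D. Duncan, *Compactness results for neck-stretching limits of instantons*, arXiv:1212.1547.

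[KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[Ło] S. Łojasiewicz, *Ensembles semi-analytiques*, IHÉS notes, 1965.

[MMR] J. Morgan, T. Mrowka, D. Ruberman, *The $L^2$-Moduli Space and a Vanishing Theorem for Donaldson Polynomial Invariants*, International Press, 1994.

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, AMS, 2004.

[Ni] T. Nishinou, *Convergence of adiabatic family of anti-self-dual connections on products of Riemann surfaces*, J. Math. Phys. 51 (2010).

[RSW] T. Ramadas, I. Singer, J. Weitsman, *Some comments on Chern–Simons gauge theory*, Comm. Math. Phys. 126 (1989).

[Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

[W1] K. Wehrheim, *Energy identity for anti-self-dual instantons on $\mathbb C\times\Sigma$*, Math. Res. Lett. 13 (2006).

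[W2] K. Wehrheim, *Uhlenbeck Compactness*, EMS, 2004.

[Wh] G. Whyburn, *Analytic Topology*, AMS, 1942.

[Wu] B. J. Wuebben, *Cobordism maps and Atiyah–Floer isomorphisms for framed instanton homology I*, arXiv:2611.10002.

[X] G. Xu, *A compactness theorem for SO(3) anti-self-dual equation with translation symmetry*, arXiv:1907.10205.
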